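\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{itheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textit{\roman{enumi})}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Cl}{\mathbb{C}}
\newcommand{\Nl}{\mathbb{N}}
\newcommand{\Zl}{\mathbb{Z}}
\newcommand{\Ql}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
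\newcommand{\GG}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ot}{\otimes}
\newcommand{\tp}[1]{^{\otimes #1}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\Ck}{\mathsf{C}}

\title{Yang-Baxter representations of the braid groups\\ in prime power dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of Rowell and Wang, as extended by Galindo and Rowell, predicts that the braid group representations of a unitary solution of the Yang-Baxter equation (R-matrix) have virtually abelian image, and finite image if the R-matrix has finite order. We prove it for all indecomposable R-matrices of prime power dimension, and for all R-matrices of dimension at most five. No assumption on the spectrum is made.

The main step is an analogue of Kazarin's theorem on conjugacy classes of prime power size for braided fusion categories. It also proves the property F conjecture for simple objects whose squared dimension is a prime power.

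Furthermore, we classify the indecomposable R-matrices of every prime dimension up to equivalence, with explicit normal forms. This leads to a complete list of unitary R-matrices in dimension three.

\medskip
\noindent{\bf Mathematics Subject Classification:} 16T25, 18M20, 20F36, 46L37
\end{abstract}

\section{Introduction}

Unitary solutions of the Yang-Baxter equation connect braid groups with subfactors, link invariants, and quantum computation. Given a Hilbert space $V$ of finite dimension $d$, an \emph{R-matrix of dimension $d$} will always mean a unitary $R\in\End(V\ot V)$ such that
\begin{align}
 (R\ot1)(1\ot R)(R\ot1)=(1\ot R)(R\ot1)(1\ot R).
\end{align}
It defines representations $\rho_R$ of the braid groups $B_n$ on $V\tp n$, in which the $k$-th generator acts as $R_k=1\tp{(k-1)}\ot R\ot1\tp{(n-k-1)}$. Two R-matrices are called \emph{equivalent} if their representations are equivalent for all $n$.

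Lechner, Pennig and Wood \cite{LPW} classified the involutive R-matrices up to this equivalence. Once the assumption $R^2=1$ is dropped, even the nature of the groups $\rho_R(B_n)$ is unknown. Rowell and Wang \cite[Conj.~3.1]{RW} conjectured that they are finite if $R$ has finite order, and Galindo and Rowell \cite{GR14} that they are always virtually abelian, i.e.\ have an abelian subgroup of finite index. In particular, braiding with a Yang-Baxter gate should never be universal for quantum computation.

The available results concern special families. They include dimension two \cite{Dye,FRW}, R-matrices with two eigenvalues \cite{RW,Le}, and R-matrices built from groups or twisted group algebras \cite{GR14,GR26}. Our first theorem only involves the dimension. Call $R$ \emph{decomposable} if there is a non-trivial orthogonal splitting $V=V_1\oplus V_2$ with $R(V_i\ot V_j)=V_j\ot V_i$ for all $i,j$. A decomposable R-matrix has a pair of opposite eigenvalues, so that, for example, every R-matrix of odd order is indecomposable.

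\begin{itheorem}\label{thm:A}
Let $R$ be an R-matrix of dimension $d$. Assume that $R$ is indecomposable and $d$ is a prime power, or that $d\leq5$. Then $\rho_R(B_n)$ is virtually abelian for every $n$, and finite if $R$ has finite order.
\end{itheorem}

This covers all indecomposable gates acting on two registers of $k$ qubits each.

In prime dimension $p$ we can say much more. Let $p$ be odd, $\zeta=e^{2\pi i/p}$, and let $\Sh v_j=v_{j+1}$, $\Ck v_j=\zeta^jv_j$ be the shift and clock operators for an orthonormal basis $\{v_j\}_{j\in\Zl_p}$ of $V$. With exponents computed in $\Zl_p$, put $\gamma_\varepsilon(U)=p^{-1/2}\sum_{a\in\Zl_p}\zeta^{\varepsilon a^2/2}U^a$.

\begin{itheorem}\label{thm:B}
Every indecomposable R-matrix of odd prime dimension $p$ is equivalent to a multiple of one of the following R-matrices:
\begin{enumerate}
 \item the identity, or a diagonal R-matrix $v_i\ot v_j\mapsto q_{ij}\,v_j\ot v_i$, $|q_{ij}|=1$;
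 \item a Gaussian $G_\varepsilon=\gamma_\varepsilon(\Sh\ot\Ck^\varepsilon)$, where $\varepsilon$ is $1$ or a fixed non-square;
 \item an affine solution $Q_t:v_i\ot v_j\mapsto v_{(1-t)i+tj}\ot v_i$, where $t\in\Zl_p\setminus\{0,1\}$;
 \item the double Gaussian $D=\gamma_1(\Sh\ot\Sh^{-1})\,\gamma_1(\Ck\ot\Ck)$.
\end{enumerate}
\end{itheorem}

The point of this theorem is the completeness of the list; solutions of these types go back to \cite{GJ}, see also \cite{GR14,GR26}. It is a linear counterpart of the classification of set-theoretic solutions of prime cardinality by Etingof, Guralnick and Soloviev \cite{EGS}. In Cor.~\ref{cor:three} we deduce a list of all R-matrices of dimension three, a case recorded as open in \cite{Le}.

\medskip

Both theorems rest on a result about braided fusion categories (over $\Cl$).

\begin{itheorem}\label{thm:C}
Let $x$ be a simple object of a braided fusion category whose squared Frobenius-Perron dimension is a prime power. Then $x$ generates a weakly group-theoretical category, and $B_n$ has finite image in $\End(x\tp n)$ for every $n$.
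\end{itheorem}

The second statement is a case of the property F conjecture of Naidu and Rowell \cite{NR}, and follows from the first one by the work of Green and Nikshych \cite{GN}. The closest earlier result is the categorical version of Burnside's lemma due to Etingof, Nikshych and Ostrik \cite{ENO11}, which produces a symmetric subcategory from an object of prime power dimension. That is not sufficient here, because $x$ may braid non-trivially with this subcategory. For finite groups, the corresponding difficulty was overcome by Kazarin \cite{Ka} with the help of Brauer's theory of blocks (see also \cite{CC}). We follow his strategy, and replace block theory by a Galois argument for a rotation operator (Lemma~\ref{lemma:block}).

The article is organized as follows. In Sect.~\ref{sec:char} we extend the subfactor approach of \cite{LPW,CL} and attach a unitary ribbon category to any R-matrix. In Sect.~\ref{sec:fusion} we pass to a fusion category and relate its dimensions to $d$. Theorems~\ref{thm:C} and \ref{thm:A} are proved in Sect.~\ref{sec:kazarin}, and Thm.~\ref{thm:B} in Sect.~\ref{sec:prime}. Sect.~\ref{sec:three} treats dimension three.

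We do not prove the Rowell-Wang conjecture in general. By Galindo's localization theorem \cite{Ga}, it would imply property F for all weakly integral unitary braided fusion categories. The first case that our method leaves open is that of indecomposable R-matrices of dimension six.

\section{R-matrices and characters of $B_\infty$}\label{sec:char}

\subsection{Blocks}

Let $\tau$ be the normalized trace on the weakly closed infinite tensor power of $\End V$, and $E_n$ the trace-preserving conditional expectation onto $\End V\tp n$. Two R-matrices of the same dimension are equivalent if and only if they have the same character $\tau\circ\rho_R$. We set
\[
 \M=\rho_R(B_\infty)'',\qquad \N_n=\M\cap\End V\tp n,\qquad
 \alpha_n=\lim_{m\to\infty}\Ad(R_{n+1}\cdots R_m)|_\M .
\]
The partial shifts $\alpha_n$ are trace-preserving endomorphisms of $\M$. Conti and Lechner \cite[Sect.~2,\,3]{CL} have shown that $\alpha_0$ is the tensor shift $x\mapsto1\ot x$, that $\N_n$ is the fixed point algebra of $\alpha_n$, and that $E_n(\M)=\N_n$. The next lemma is an ergodic argument in the manner of Gohm and K\"ostler \cite{GK}.

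\begin{lemma}\label{lemma:slide}
$E_{n+l}(\alpha_n^l(x))=E_n(x)$ for all $x\in\M$ and $n,l\geq0$.
\end{lemma}
\begin{proof}
As $\alpha_n(R_j)=R_{j+1}$ for $j>n$, we have $\alpha_n\alpha_m=\alpha_{m+1}\alpha_n$ for $m\geq n$, and hence $\alpha_n^{j+1}=\alpha_{n+j}\alpha_n^j$. Let $y\in\N_{n+l}$. For $j\geq l$, it is fixed by $\alpha_{n+j}$, so $\tau(y\alpha_n^j(x))$ does not depend on $j\geq l$. Averaging over $j$ and using the mean ergodic theorem gives $\tau(y\alpha_n^l(x))=\tau(yE_n(x))$. Both sides of the claimed equation lie in $\N_{n+l}$, so they coincide.
\end{proof}

\begin{definition}
Fix minimal projections $e_i\in\N_1$ with sum $1$. The \emph{blocks} of $R$ are the spaces $V_i=e_iV$, and we write $d_i=\dim V_i$.
\end{definition}

The description of $\alpha_0$, applied to $R$ and $R^*$, gives $R^{\pm1}(e_i\ot1)R^{\mp1}=1\ot e_i$. Thus $R(V_i\ot V_j)=V_j\ot V_i$, and an indecomposable R-matrix has a single block. By minimality, $E_1(R(e_i\ot e_i))=z_i\tau(e_i)e_i$ for some $z_i\in\Cl$.

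\begin{lemma}
$z_i\neq0$.
\end{lemma}
\begin{proof}
We adapt the dimension count of \cite[Sect.~2.2]{LPW}. Restricting $R$ to $V_i\ot V_i$, suppose that its right partial trace vanishes. Put $u_j=R_{n-1}\cdots R_j$ for $j<n$, and $u_n=1$. For $k<j$, the braid relations give $u_ku_j^*=yR_{n-1}y'$ with $y,y'\in\rho_R(B_{n-1})$, whence $E_{n-1}(u_ku_j^*)=0$. So if $T\subset\rho_R(B_{n-1})$ is orthonormal with respect to $\tau$, then so is the family $(tu_j)_{t\in T,\,j\leq n}$. By induction, $n!\leq d_i^{2n}$ for all $n$, which is false.
\end{proof}

\subsection{The ribbon category of an R-matrix}

By a \emph{unitary ribbon category} we mean a $C^*$-tensor category with conjugates, simple unit, sums, subobjects, and a unitary braiding $c$. It may have infinitely many simple objects. We write $d(U)$ for dimensions, $\theta_U$ for twists, and often omit the sign $\ot$ between objects. For a word $w=(i_1,\ldots,i_n)$, let $V_w=V_{i_1}\ot\cdots\ot V_{i_n}$, with projection $e_w\in\N_n$. The following construction is a colored form of the one familiar from positive Markov traces \cite{We,Xu}.

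\begin{proposition}\label{prop:cat}
There is a $\Zl$-graded unitary ribbon category $\CC_R$, generated by simple objects $X_i$ of degree one and dimension $|z_i|^{-1}$, with unital ${}^*$-embeddings
\[
 \Phi:\End(X_{i_1}\cdots X_{i_n})\to\End V_w .
\]
These respect tensor products and normalized traces, and send a braid $b$ preserving $w$ to $\rho_R(b)|_{V_w}$.
\end{proposition}
\begin{proof}
Put $\nu_w=\prod_j(|z_{i_j}|\tau(e_{i_j}))^{-1}$. To the closure of a braid $b$ preserving $w$, assign the number $\nu_w\tau(\rho_R(b)e_w)$. It is invariant under conjugation, and a Markov stabilization of color $i$ multiplies it by $(z_i/|z_i|)^{\pm1}$. We obtain an invariant of colored oriented framed links which is multiplicative on distant unions. Evaluating it on closures defines a trace $\operatorname{tr}$ on the linear ${}^*$-category of colored oriented framed tangles.

We claim that the forms $\operatorname{tr}(T_1^*T_2)$ are positive semidefinite of finite rank. Bending strands and composing with braids are isometries, so it suffices to treat endomorphisms $T$ of an upward oriented word $w$, of length $n$ say. By Alexander's theorem, such a tangle is the right partial closure of a braid $b$ on some word $ww'$. Set
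\[
 \Phi(T)=\nu_{w'}E_n(\rho_R(b)e_{ww'})\in e_w\N_ne_w .
\]
Clearly $\Phi(T^*)=\Phi(T)^*$ and $\operatorname{tr}T=\nu_w\tau(\Phi(T))$. To present $T$ together with $l$ further strands on its right, one moves the strands $w'$ across these $l$ strands, which amounts to applying $\alpha_n^l$. So Lemma~\ref{lemma:slide} gives $\Phi(T\ot1)=\Phi(T)\ot1$. Taking for the $l$ strands the auxiliary strands of a second tangle $T'$, it also gives $\Phi(T'T)=\Phi(T')\Phi(T)$. Hence
\[
 \operatorname{tr}(T_1^*T_2)=\nu_w\tau(\Phi(T_1)^*\Phi(T_2))
\]
for any presentations of $T_1,T_2$. This proves the claim, and shows that $\Phi$ is well defined, with kernel the null space of the form. The identity $\Phi(1\ot T)=1\ot\Phi(T)$ holds because $\alpha_0$ is the shift. We define $\CC_R$ by dividing by all null spaces, which form a tensor ideal, and adding sums and subobjects. The degree is the signed number of strands.
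\end{proof}

\section{Yang-Baxter fusion categories}\label{sec:fusion}

We first recall some facts which hold in unitary ribbon categories, and also in ribbon fusion categories with positive dimensions. Let $M_{U,Y}=c_{Y,U}c_{U,Y}$ be the monodromy and $s(U,Y)=s(Y,U)$ its normalized trace. Then $|s(U,Y)|\leq1$, with equality if and only if $M_{U,Y}$ is scalar. For simple $Y$,
\begin{align}\label{eq:mult}
 s(UU',Y)=s(U,Y)\,s(U',Y),\qquad s(\bar U,Y)=\overline{s(U,Y)} .
\end{align}
Two objects \emph{centralize} each other if their monodromy is trivial, and an object centralizing all objects is \emph{transparent}. A simple transparent object has twist $1$ (a boson) or $-1$ (a fermion).

We call the category \emph{reduced} if $1$ is its only transparent boson. There is then at most one transparent fermion $f$. It is invertible, and $fY\not\cong Y$ for all simple $Y$ because $\theta_{fY}=-\theta_Y$. Consequently, in a reduced category,
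\begin{align}\label{eq:inv}
 Y\text{ simple and }Y\bar Y\text{ transparent}\quad\Longrightarrow\quad Y\text{ invertible}.
\end{align}
In general, the transparent bosons generate $\Rep G$ for a compact group $G$, and de-equivariantization gives a faithful dominant braided functor $F$ to a reduced category, which we call the \emph{reduction} (\cite[Sect.~3--5]{Mu00}; see \cite{DGNO} for fusion categories). For simple $Y$, the simple summands of $F(Y)$ have equal dimensions and twist $\theta_Y$. Moreover, $\Hom(FU,FU')=\bigoplus_g\Hom(gU,U')\ot\Cl^{d(g)}$, where $g$ runs over the transparent bosons.

\subsection{Finiteness}

Let $F:\CC_R\to\D$ be the reduction and $x_1,\ldots,x_r$ the simple summands of the objects $F(X_i)$. Put $Z=\bigoplus_jx_j\bar x_j$, and let $\D_0\subset\D$ be the subcategory generated by $Z$. Invertible objects have scalar monodromy with each $x_j$ and therefore centralize $\D_0$. The next lemma uses a commutator estimate as in Jordan's theorem on finite linear groups.

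\begin{lemma}\label{lemma:gap}
There is $\varepsilon>0$ such that $0\leq s(Z,Y)\leq1-\varepsilon$ for every non-invertible simple $Y\in\D$.
\end{lemma}
\begin{proof}
Write $M_{x_j,Y}=\lambda_j+N_j$ with $\lambda_j=s(x_j,Y)$. In the $2$-norm of the normalized trace, $\|N_j\|_2^2=1-|\lambda_j|^2$. Choose $k$ such that $\eta=\|N_k\|_2$ is maximal. Then $\eta>0$ by \eqref{eq:mult} and \eqref{eq:inv}, and
\[
 0\leq s(Z,Y)=d(Z)^{-1}\sum\nolimits_jd(x_j)^2|\lambda_j|^2\leq1-\eta^2/d(Z).
\]
We have to bound $\eta$ from below. If $W\subset x_jY$ is simple, then $Y\subset\bar x_jW$. So non-zero projections in $\End(x_jY)$ have normalized trace at least $d(x_j)^{-2}$, and $\|N_j\|\leq d(x_j)\eta$.

On $x_jx_kY$, let $M_j=M_{x_j,x_k}\ot1$ and $N=1\ot N_k$. By naturality, $N$ commutes with $M_{x_j,x_kY}=M_j(\lambda_j+N_j')$, where $N_j'$ is unitarily conjugate to $1\ot N_j$. Hence
\begin{align}\label{eq:upper}
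 (1-\eta^2)\,\|[M_j,N]\|_2^2\leq4d(x_j)^2\eta^4 .
\end{align}
Decompose $N_k=\sum_WN_W$ orthogonally, where $W$ runs over the simple summands of $\bar x_kx_k$, and $N_W$ is a sum of maps $(1\ot v)(u\ot1)$ with $u:x_k\to x_kW$ and $v:WY\to Y$. The term $W=1$ vanishes because $N_k$ has trace zero. In the normalized left partial trace of $M_j(1\ot N_W)M_j^*$, the closed strand $x_j$ can be pulled off $x_k$ and then only encircles $W$. This partial trace is therefore $\overline{s(x_j,W)}N_W$, and
\[
 \sum\nolimits_j\|[M_j,N]\|_2^2=2\sum_{W\neq1}\sum\nolimits_j\big(1-\operatorname{Re}s(x_j,W)\big)\|N_W\|_2^2\geq C\eta^2 .
\]
Here $C>0$ is independent of $Y$, since none of the finitely many non-trivial summands of $Z$ is transparent. Comparison with \eqref{eq:upper} gives $\eta^2\geq C/(C+4d(Z))$.
\end{proof}

We combine this with a theorem of Longo and Roberts \cite[Thm.~5.31]{LR}: Objects of unitary ribbon categories are amenable, so that
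\begin{align}\label{eq:amenable}
 \lim_{n\to\infty}(\dim\End U^n)^{1/2n}=d(U).
\end{align}

\begin{lemma}\label{lemma:finite}
$\D_0$ is a fusion category. There are $m,k\geq1$ such that each $x_j^mZ^k$ contains an invertible object $h_j$.
\end{lemma}
\begin{proof}
Let $w_U(Y)=\dim\Hom(Y,U)\,d(Y)/d(U)$ be the weight of a simple object $Y$ in $U$, and $\pi(U)$ the total weight of the invertible objects. Since $\pi(Z^{2n})\geq d(Z)^{-2n}\dim\End Z^n$, we can use \eqref{eq:amenable} to fix $n$ such that $a:=\pi(Z^n)-(1-\varepsilon)^n>0$. For any $U$, Lemma~\ref{lemma:gap} and \eqref{eq:mult} give
\[
 \pi(UZ^k)+(1-\varepsilon)^n\geq s(UZ^k,Z^n)=\sum\nolimits_Yw_{Z^n}(Y)\,s(U,Y)\,s(Z,Y)^k ,
\]
and therefore
\begin{align}\label{eq:liminf}
 \liminf_{k\to\infty}\pi(UZ^k)\geq\operatorname{Re}\sum_{g\text{ invertible}}w_{Z^n}(g)\,s(U,g)-(1-\varepsilon)^n .
\end{align}

For $U\in\D_0$, the right hand side equals $a$. Let $Y\in\D_0$ be simple, and let $\ell\leq d(Y)^2$ be the order of its stabilizer in the group of invertible objects of $\D_0$. The orbit of $Y$ has weight $d(Y)^2\pi(\bar YZ^k)/\ell\geq\pi(\bar YZ^k)$ in $Z^k$. So there are at most $1/a$ orbits.

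Next choose $m\geq1$ such that the finitely many phases $s(x_j,g)^m$, with $g\subset Z^n$ invertible, are all close to $1$. Then \eqref{eq:liminf} with $U=x_j^m$ yields the objects $h_j$. For invertible $g\in\D_0$ we find $s(x_j,g)^m=s(h_j,g)=1$. Thus the homomorphism $g\mapsto(s(x_j,g))_j$ has finite image, and its kernel has order at most two. So each orbit is finite.
\end{proof}

\begin{proposition}\label{prop:fusion}
There is a reduced unitary ribbon fusion category $\F_R\supset\D_0$, generated by simple objects $\tilde x_j$ with $\tilde x_j\ot\overline{\tilde x_j}=x_j\bar x_j$, such that the representations of the pure braid group on $x_{j_1}\cdots x_{j_n}$ and on $\tilde x_{j_1}\cdots\tilde x_{j_n}$ differ only by a one-dimensional character. Some power $x_j^n$, $n\geq1$, contains an invertible object.
\end{proposition}
\begin{proof}
Consider $\Zl^r$-graded Hilbert spaces, with generators $\delta_j$, braided by a unitary bicharacter $\beta$ such that
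\[
 \beta_{jj}^{m^2}=\theta_{h_j}^{-1},\qquad \beta_{jk}^{m^2}=s(h_j,h_k)^{-1},\quad\beta_{kj}=1\quad(j<k).
\]
In the product of $\D$ with this category, let $\tilde\D$ be generated by the objects $\tilde x_j=x_j\boxtimes\delta_j$. It is $\Zl^r$-graded with trivial component $\D_0$, so each component has finitely many simple objects. As $s(h_j,h_k)=s(h_j,x_k)^m$, the invertible objects $(h_j\boxtimes\delta_j^m)^m$ are transparent bosons of $\tilde\D$. Hence the reduction $\F_R$ of $\tilde\D$ is a fusion category. No non-trivial transparent boson lies in $\D_0$, so $\D_0$ embeds fully and the $\tilde x_j$ remain simple.

Finally, some power of $\tilde x_j$ contains the unit of $\F_R$. The corresponding summand of $x_j^n$ has scalar monodromy with all $x_k$, and is invertible by \eqref{eq:inv}.
\end{proof}

\subsection{Integrality}

\begin{proposition}\label{prop:divides}
Let $x$ be a simple summand of $F(X_i)$. Then $d(x)^2$ and $d(X_i)^2$ are integers dividing $d_i^2$.
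\end{proposition}
\begin{proof}
Let $\lambda=d_i/d(X_i)$. For simple $Y\subset X_i^n$, the number $\lambda^nd(Y)$ is the rank of a projection in $\End V_i\tp n$, hence an integer. By Prop.~\ref{prop:fusion}, we can choose $n\geq1$ and $Y$ such that $F(Y)$ is a sum of invertible objects. Thus $\lambda^n\in\Ql$, and since $d(X_i)\in\Nl\,d(x)$, also $d(x)^n\in\Ql$. But $d(x)$ is a real cyclotomic integer \cite{ENO05}, so its conjugates are $\pm d(x)$, and $d(x)^2\in\Nl$.

Now $\lambda^2$ is rational; let $b$ be its denominator. Then $b^n$ divides the integer $d(Y)^2$ for all simple $Y\subset X_i^n$. (This number is a rational algebraic integer.) So $X_i^n$ has length at most $d(X_i)^nb^{-n/2}$, and \eqref{eq:amenable} forces $b=1$.
\end{proof}

\section{Objects of prime power dimension}\label{sec:kazarin}

In this section unitarity is not needed. Let $\F$ be a braided fusion category generated by a simple object $x$ with $d(x)^2=p^k$, where $d$ is the Frobenius-Perron dimension. The Galois conjugates of any $d(Y)$ are real and have modulus at most $d(Y)$. Equality holds for products of copies of $x$ and $\bar x$, and hence for their summands. So $d(Y)^2\in\Nl$ for all simple $Y$. Such weakly integral categories have a canonical ribbon structure with positive dimensions, and the subcategory $\A$ generated by $Z=x\bar x$ is integral \cite[Sect.~8]{ENO05}.

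\subsection{Two arithmetic lemmas}

The block idempotents of a finite group at a prime $q$ are supported on elements of order prime to $q$ (Osima's theorem). The following lemma is our substitute for this fact. We write $v_q$ for the $q$-adic valuation, and recall that twists in ribbon fusion categories are roots of unity.

\begin{lemma}\label{lemma:block}
Let $U$ be an object of a ribbon fusion category, and $W$ a simple object whose twist has order divisible by the prime $q$. There is a constant $C$ such that
\[
 v_q\big(\dim\Hom(W,U^n)\big)\geq v_q(n)-C,\qquad n\geq1 .
\]
\end{lemma}
\begin{proof}
The category and its ribbon structure are defined over a number field $L$ \cite{ENO05}. The operator $c_{U,U^{n-1}}(\theta_U\ot1)$ has $n$-th power $\theta_{U^n}$. Its eigenvalues $\xi$ on $\Hom(W,U^n)$ therefore satisfy $\xi^n=\theta_W$, and have order divisible by $q^{v+1}$, $v=v_q(n)$. So $q^v$ divides $[\Ql(\xi):\Ql]$, which divides $[L(\xi):L]\,[L:\Ql]$. The characteristic polynomial has coefficients in $L$, and we have shown that the degree of each of its irreducible factors has valuation at least $v-v_q([L:\Ql])$.
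\end{proof}

For simple $Y$, the number $d(U)s(U,Y)$ is an eigenvalue of the fusion matrix of $U$, and thus an algebraic integer. This leads to Burnside's lemma, cf.\ \cite[Sect.~7]{ENO11}.

\begin{lemma}\label{lemma:burnside}
Let $x,Y$ be simple objects of a weakly integral braided fusion category, with $d(x)^2$ and $d(Y)^2$ coprime. Then $|s(x,Y)|\in\{0,1\}$.
\end{lemma}
\begin{proof}
Both $d(x)^2s(x,Y)$ and $d(Y)^2s(x,Y)$ are algebraic integers, and hence so is $s(x,Y)$. The conjugates of $d(x)s(x,Y)$ have modulus at most $d(x)$, so those of $s(x,Y)$ have modulus at most one. Kronecker's theorem applies.
\end{proof}

\subsection{Kazarin's theorem for braided fusion categories}

\begin{theorem}\label{thm:kazarin}
Assume that $\F$ is reduced. Then all twists in $\A$ have $p$-power order, and the dimension of the reduction $\B$ of $\A$ is a power of $p$. For odd $p$, the category $\B$ is modular.
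\end{theorem}
\begin{proof}
If $p$ is odd and $\F$ has a transparent fermion $f$, let $\GG$ be a minimal non-degenerate extension of $\F$. That is, $\GG\supset\F$ is non-degenerate of dimension $2\dim\F$, and $1,f$ are its only simple objects centralizing $\F$. It exists by \cite{JFR}, and is weakly integral. In all other cases let $\GG=\F$.

\emph{Step 1: a vanishing sum.} Suppose that the twist of a simple $W\in\A$ has order divisible by a prime $q\neq p$. The same is then true of $gW$ for all transparent simple $g\in\GG$, because $g\neq1$ only occurs for $p=2$, when $q$ is odd. For simple $U$, the sum $\sum_Yd(Y)^2s(U,Y)$ over the simple objects of $\GG$ equals $\dim\GG$ if $U$ is transparent, and vanishes otherwise \cite{Mu03}. Applied to the summands of $\bar WZ^n$, this gives
\[
 \sum_Yd(Y)^2\,s(\bar W,Y)\,|s(x,Y)|^{2n}
 =\frac{\dim\GG}{d(W)\,p^{kn}}\sum_{g\text{ transparent}}\dim\Hom(gW,Z^n).
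\]
Fix an embedding $\bar\Ql\subset\bar\Ql_q$. The numbers $|s(x,Y)|^2=s(Z,Y)$ are $q$-adically integral because $d(Z)=p^k$. Let $\Omega$ be the set of those $Y$ for which this number is a $q$-adic unit. We put $n=j!$ and take the $q$-adic limit $j\to\infty$. Then $|s(x,Y)|^{2n}$ tends to $1$ on $\Omega$ and to $0$ elsewhere, while the right hand side tends to zero by Lemma~\ref{lemma:block}. We arrive at the exact identity
\begin{align}\label{eq:vanish}
 \sum_{Y\in\Omega}d(Y)^2s(\bar W,Y)=0 .
\end{align}

\emph{Step 2: reduction modulo $p$.} Let $P$ be the group of invertible objects of $\GG$. It centralizes $\A$, so it preserves $\Omega$ and the terms of \eqref{eq:vanish}. If $u\in P$ fixes $Y\in\Omega$, then $s(x,u)=1$ because $s(x,Y)\neq0$. So $u$ centralizes $\F$. Hence all $P$-orbits in $\Omega$ have length $|P|$ or $|P|/2$, the latter only if $\GG\neq\F$, and thus only for odd $p$.

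Let $\mathfrak p$ be a prime of $\bar\Ql$ above $p$, and divide \eqref{eq:vanish} by $|P|$. An orbit with $p\mid d(Y)^2$ contributes $d(Y)$ or $d(Y)/2$ times the algebraic integer $d(Y)s(\bar W,Y)$. This vanishes modulo $\mathfrak p$.

The remaining $Y\in\Omega$ satisfy $|s(x,Y)|=1$ by Lemma~\ref{lemma:burnside}. Any simple $Y$ with this property centralizes $\A$, so $s(\bar W,Y)=1$, and $Y\bar Y$ centralizes $\F$. Thus either $Y\in P$, or else $\GG\neq\F$ and $Y\bar Y=1\oplus f$. The orbit $P$ contributes $1$. If $Y,Y'$ are both of the second kind, then $Y\bar Y'$ has dimension $2$ and summands of dimension $1$ or $\sqrt2$, so it contains an invertible object. The objects of the second kind therefore form at most one orbit, which contributes $\frac12\cdot2=1$.

So \eqref{eq:vanish} yields $1\equiv0$, or $2\equiv0$ with $p$ odd, modulo $\mathfrak p$. This contradiction proves the claim about twists.

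\emph{Step 3: the dimension.} By the Cauchy theorem of Ng and Schauenburg \cite{NS07}, the dimension of an integral fusion category $\B$ and the order of the twist of its Drinfeld center $\mathcal Z(\B)$ have the same prime factors. If $\B$ is modular, then $\mathcal Z(\B)=\B\boxtimes\B^{\rm rev}$ and we are done. This is the case for odd $p$, as no twist equals $-1$.

There remains the case that $p=2$ and $\B$ has a transparent fermion $f$. The sign $s(f,Y)$ splits $\mathcal Z(\B)$ into an even and an odd part of equal dimension. The mutually centralizing subcategories $\B$ and $\B^{\rm rev}$ generate a category of dimension $\frac12(\dim\B)^2$, which must be the even part. So $\theta_Y^n=1$ for even $Y$ if $n$ is a large power of $2$. By \cite[Sect.~2,\,5]{NS10}, the number
\[
 (\dim\B)^{-1}\sum\nolimits_Ys(f,Y)\,d(Y)^2\,\theta_Y^n\qquad(Y\in\mathcal Z(\B)\text{ simple})
\]
is a generalized Frobenius-Schur indicator of the regular object of $\B$: It is the trace of an operator with $n$-th power $\theta_f=-1$. So it is a sum of primitive $2n$-th roots of unity, and it lies in a number field independent of $n$. For large $n$, the automorphism $e^{\pi i/n}\mapsto-e^{\pi i/n}$ both fixes and negates it. So it vanishes, which forces $\theta_Y^n=1$ for odd $Y$ as well.
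\end{proof}

\subsection{Braid group images}

We use the following properties of weakly group-theoretical fusion categories. This class contains the categories of prime power dimension \cite[Thm.~8.28]{ENO05}. It is closed under graded extensions, equivariantizations, products, and images of dominant tensor functors \cite[Prop.~4.1]{ENO11}. In particular, it contains any braided fusion category generated by subcategories in the class, since the braiding makes multiplication a tensor functor. In a braided category in the class, the braid group representations of every object have finite image \cite{GN}.

\begin{proof}[Proof of Thm.~\ref{thm:C}]
We use induction on the dimension of the category $\F$ generated by $x$. If $\F$ is reduced, it is a cyclic extension of $\A$, which is an equivariantization of $\B$, and Thm.~\ref{thm:kazarin} applies. Otherwise $\F$ is an equivariantization of its reduction, which has smaller dimension. The reduction is generated by the simple summands of $F(x)$. Their squared dimensions are integers dividing $d(x)^2$, so the induction hypothesis applies to each of them.
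\end{proof}

The next statement contains Thm.~\ref{thm:A}. We count $1$ as a prime power.

\begin{theorem}\label{thm:images}
Let $R$ be an R-matrix such that for each block, $d_i$ or $|z_i|^{-2}$ is a prime power. Then all groups $\rho_R(B_n)$ are virtually abelian, and finite if $R$ has finite order.
\end{theorem}
\begin{proof}
By Prop.~\ref{prop:divides} and $d(X_i)\in\Nl\,d(x)$, the generators of $\F_R$ satisfy the hypothesis of Thm.~\ref{thm:C}. So $\F_R$ is weakly group-theoretical, and a subgroup $H$ of finite index in the pure braid group $P_n$ acts trivially on all objects $\tilde x_{j_1}\cdots\tilde x_{j_n}$. By Prop.~\ref{prop:fusion}, $H$ acts on each $x_{j_1}\cdots x_{j_n}$ through a character of $P_n$. As $F$ is faithful, Prop.~\ref{prop:cat} shows that $\rho_R(H)$ is abelian.

If $R$ has finite order, the standard generators of $P_n$ have finite order both in $\D$ and in $\F_R$. The finitely many characters then have finite order, and $\rho_R(H)$ is finite.
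\end{proof}

For indecomposable $R$ we have $z_1=d^{-2}\Tr R$. So the conclusion also holds in any dimension, provided that $d^4/|\Tr R|^2$ is a prime power.

\section{Normal forms in prime dimension}\label{sec:prime}

Throughout this section, $R$ has odd prime dimension $p$ and a single block. We show that it is equivalent to one of the R-matrices of Thm.~\ref{thm:B}. Write $\CC=\CC_R$ and $X=X_1$, so that $d(X)\in\{1,\sqrt p,p\}$.

If $d(X)=1$, then $R$ is scalar. If $F(X)$ is a sum of $p$ invertible objects $x_j$, the link invariant only depends on writhes and linking numbers. Then $R$ has the character of a diagonal R-matrix with $q_{jj}=\theta_{x_j}$ and $q_{jk}q_{kj}=s(x_j,x_k)$. By Prop.~\ref{prop:divides}, the only other possibility is that $x=F(X)$ is simple with $d(x)^2\in\{p,p^2\}$. We assume this from now on, and apply Thm.~\ref{thm:kazarin} to $\F_R$, where $\A=\D_0$.

\subsection{Parameterization by bicharacters}

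\begin{lemma}\label{lemma:pointed}
The simple objects of $\B$ form an abelian group $A$, and the image of $Z=x\bar x$ in $\B$ is $\bigoplus_{a\in A}a$. Furthermore, $|\tau(R^2)|^2=|A|^{-1}$.
\end{lemma}
\begin{proof}
By \eqref{eq:inv} and Thm.~\ref{thm:kazarin}, the simple objects of $\A$ centralizing $\A$ are exactly its invertible objects, and have twist $1$. Let $\Gamma$ be the group they form. For $1\neq g\in\Gamma$ we have $s(x,g)\neq1$, so $\theta_{gx}\neq\theta_x$ and $g\not\subset Z$. Thus the image of $Z$ contains the unit once.

Let $A$ be the group of invertible objects of $\B$, and let $Y\in\A$ be a simple object whose image contains a non-trivial $a\in A$. Then $Y$ is not invertible, so its image is not simple. Hence $gY\cong Y$ for some $1\neq g\in\Gamma$, which gives $s(x,Y)=0$, and $s(Z,a)=0$. Monodromy with $A$ grades $\B$ by the dual group of $A$, and it follows that all homogeneous components of $Z$ have the same dimension $d(Z)/|A|$.

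If $|A|=d(Z)$, these components are invertible, and they generate $\B$. Otherwise $|A|\in\{1,p\}$. The simple objects of the integral modular category $\B$ have $p$-power dimension, so $\dim\B\equiv|A|$ modulo $p^2$, and again $\dim\B=|A|$. Each degree thus contains a single simple object, and the form of $Z$ follows. Finally, $|\tau(R^2)|^2=s(Z,x)=d(Z)^{-1}$, as $s(x,Y)=0$ for all non-trivial simple $Y\subset Z$.
\end{proof}

The degree zero part $\CC_0$ of $\CC$ has reduction $\B$. So its transparent objects form $\Rep K$ for a compact group $K$, and $\CC_0=\B^K$. Let $\E$ be the de-equivariantization of all of $\CC$ by $\Rep K$ \cite{Mu04}. This is a $\Zl$-graded $C^*$-tensor category with $\E^K=\CC$ and $\E_0=\B$. It need not be braided, but the morphisms $c_{U,X}$ are natural with respect to all morphisms of $\E$ in the variable $U$. The image $y\in\E$ of $X$ is simple, and $y\bar y\cong\bar yy\cong\bigoplus_aa$. We denote the image of $c_{X,X}$ by $R$ again.

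\begin{proposition}\label{prop:kappa}
There are a non-degenerate bicharacter $\kappa$ of $A$, a phase $\mu$, and unitaries $u(a)\in\End(yy)$ such that
\begin{gather}\label{eq:kappa}
\begin{gathered}
 u(a)u(b)=\kappa(a,b)^{-1}u(a+b),\qquad u_1(a)u_2(b)=\kappa(a,b)\,u_2(b)u_1(a),\\
 R=\mu|A|^{-1/2}\sum\nolimits_au(a),
\end{gathered}
\end{gather}
and all non-trivial monomials $u_1(a_1)\cdots u_n(a_n)$ have trace zero. In particular, $\kappa$ and $\mu$ determine the character of $R$. The quadratic form $\kappa(a,a)$ is non-degenerate.
\end{proposition}
\begin{proof}
Define $u(a):yy\to yay\to yy$ by choosing unitaries $y\to ya$ and $ay\to y$. These operators form a projective representation of $A$, and the monomials form an orthonormal basis of $\End(y^{n+1})$. As $\Hom(ay,yb)$ is one-dimensional, the second relation holds for some bicharacter $\kappa$.

By naturality, $R_2u_1(a)R_2^{-1}=R_1^{-1}u_2(a)R_1$. The left side is a combination of monomials $u_1(a)u_2(\,\cdot\,)$, and the right side one of monomials $u_1(\,\cdot\,)u_2(a)$. So both equal $c_au_1(a)u_2(a)$ for a phase $c_a$. Writing $R=\sum_br(b)u(b)$, this says
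\[
 \sum\nolimits_br(b)\kappa(a,b)^{-1}u(b)=c_a\,u(a)\sum\nolimits_br(b)u(b).
\]
Hence $\kappa$ is non-degenerate and $|r|$ is constant. We rescale the $u(b)$, keeping $u(0)=1$, such that $r$ is constant. Then $c_au(a)u(b)=\kappa(a,a+b)^{-1}u(a+b)$, and setting $b=0$ gives the first relation. Finally, $\tau(R^2)=\mu^2|A|^{-1}\sum_a\kappa(a,a)$, so the last claim follows from Lemma~\ref{lemma:pointed}.
\end{proof}

The R-matrices of Thm.~\ref{thm:B} realize the following bicharacters, as one checks from $\Ck\Sh=\zeta\Sh\Ck$. In each case, non-trivial monomials are non-trivial Weyl operators and thus have trace zero.
\begin{itemize}
\item For $G_\varepsilon$, take $u(a)=\zeta^{\varepsilon a^2/2}(\Sh\ot\Ck^\varepsilon)^a$. Then $\kappa(a,a')=\zeta^{\varepsilon aa'}$.
\item For $Q_t$, take $u(a,b)=\zeta^{-ab}(\Sh^{-t}\ot\Sh)^a(\Ck\ot\Ck^{-1})^b$. Then $\kappa((a,b),(a',b'))=\zeta^{tba'-ab'}$.
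\item For $D$, let $U=\Sh\ot\Sh^{-1}$ and $U'=\Ck\ot\Ck$. The sequences $U_1,U'_2,U_3,\ldots$ and $U_1',U_2,U_3',\ldots$ commute with each other, and both satisfy the relations of the Gaussian $G_1$. So $D$ is an R-matrix whose character belongs to $\kappa=\zeta^{aa'+bb'}$.
\end{itemize}
The first item settles the case $|A|=p$.

\subsection{The constraint imposed by the dimension}

Let $|A|=p^2$, so that $d(X)=p=\dim V$. It remains to show that $\kappa$ is one of the bicharacters in the last two items. We proceed in three steps.

\emph{The order of $K$ is finite and prime to $p$.} The group $K$ fixes $R$ and permutes the lines $\Cl u(a)$, so it acts on $A$ preserving $\kappa$. Let $K_0$ be the kernel of this action. The category $\B^{K_0}$ is generated by the algebra $y\bar y$. Its summands $a$ are $K_0$-equivariant, and multiplication gives equivariant isomorphisms $a\ot b\cong a+b$. So these summands are all the simple objects of $\B^{K_0}\supset\Rep K_0$, and $K_0$ is trivial. Thus $K$ embeds into the orthogonal group of a non-degenerate quadratic form on $\Zl_{p^2}$ or $\Zl_p^2$, which has order $2$ or $2(p\pm1)$.

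\emph{A module category.} As $\CC_0$ is a fusion category, its Brauer-Picard group is finite \cite{ENO10}, so $\CC$ has an invertible object $h$ of positive degree. Let $\CC^+$ be the full subcategory of sums of summands of the $X^n$, $n\geq0$. Modulo any power of $h$, the fusion ring of $\CC$ has finite rank, so each of its basis elements occurs in a positive power of $X$. After replacing $h$ by a power, we therefore have $h\in\CC^+$, and $\CC$ arises from $\CC^+$ by inverting $h$. Prop.~\ref{prop:cat} gives a tensor functor $\Phi$ from $\CC^+$ to vector spaces with $\Phi(X)=V$. It preserves dimensions because $d(X)=\dim V$. So $\Phi(h)$ is invertible, and $\Phi$ extends to $\CC$.

Now $\E$ is the category of modules over the function algebra $O\in\Rep K$. It therefore acts on the semisimple category of $\Phi(O)$-modules, compatibly with $K$, and $y$ multiplies dimensions by $p$. Since $\Phi(O)^K=\Cl$, the group $K$ is transitive on the simple modules. So these have equal dimension, their number is prime to $p$, and all $A$-orbits have equal length. Hence $A$ fixes each simple module $m$. It follows that $ym$ has length $p$ and $\dim\End(ym)=p^2$, so $ym$ is isotypic. We obtain simple modules $m_j$ with $ym_{j-1}\cong m_j^{\oplus p}$, and $p$-dimensional spaces $H_j=\Hom(m_j,ym_{j-1})$.

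\emph{Weyl operators.} After choosing isomorphisms $am_j\cong m_j$, the morphism $u(a)$ acts on $H_{j+1}\ot H_j$ as a product $r_{j+1}(a)\ot l_j(a)$. By \eqref{eq:kappa}, $l_j$ and $r_j$ are projective representations of $A$ on $H_j$ with
\[
 l_j(a)r_j(b)=\kappa(a,b)\,r_j(b)l_j(a).
\]
The $p^2$ operators $l_1(a)$ thus span the joint eigenspaces of $\Ad r_1$ in $\End H_1$, which are one-dimensional. So $r_1(b)$ is proportional to $l_1(Tb)$ for an endomorphism $T$ of $A$, and $\kappa(a,b)$ is the commutator of $l_1(a)$ and $l_1(Tb)$. In particular, $A$ carries a non-degenerate alternating form, and $A=\Zl_p^2$.

We now write bicharacters as $2\times2$-matrices over $\Zl_p$. Let $J$ be the standard alternating matrix, and $\kappa=\sigma+\omega J$ with $\sigma$ symmetric and $\omega\in\Zl_p$. Let $wJ$ and $w'J$ be the commutator forms of $l_1$ and $r_1$. Then $\kappa=wJT$ and $w'=w\det T$. An element $k\in K$ taking $m_0$ to $m_1$ has $\det k=\pm1$, and shows that $r_2$ has commutator form $(\det k)w'J$. The commutator form of $u$ is $\kappa^{\mathsf T}-\kappa$. Altogether,
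\[
 ww'=\det\kappa=\det\sigma+\omega^2,\qquad w+(\det k)\,w'=-2\omega .
\]
If $\det k=1$, then $-\det\sigma=(w-w')^2/4$. So the non-degenerate form $\sigma$ is hyperbolic, and in a suitably scaled isotropic basis, $\kappa$ is the bicharacter of some $Q_t$ with $t\neq0,1$. If $\det k=-1$, then $\omega=0$ because $k$ preserves $\kappa$. So $\det\sigma=w^2$, and in a suitable basis $\kappa$ is the bicharacter of $D$. This finishes the proof of Thm.~\ref{thm:B}.\qed

\section{Example: dimension three}\label{sec:three}

In dimension two, every R-matrix is equivalent to a diagonal one, to a multiple of the identity, or to a multiple of the two-dimensional Gaussian \cite{Dye,Le}. Given an R-matrix $S$ on $\Cl^2$ and phases $\mu,\nu$, let $S\boxplus_\nu\mu$ be the R-matrix on $\Cl^2\oplus\Cl$ which acts as $S$ on $\Cl^2\ot\Cl^2$, as $\mu$ on $\Cl\ot\Cl$, and as $\nu$ times the flip on mixed tensors. For $\nu=1$, this is the box sum of \cite{LPW}.

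\begin{corollary}\label{cor:three}
Every R-matrix of dimension three is equivalent to a diagonal R-matrix, to a multiple of one of
\[
 1,\quad G_1,\quad G_{-1},\quad Q_{-1},\quad D,
\]
or to $S\boxplus_\nu\mu$, where $S$ is a multiple of the two-dimensional identity or Gaussian.
\end{corollary}
\begin{proof}
The case of one block was treated in Sect.~\ref{sec:prime}, and with three blocks, $R$ is diagonal. Suppose that $d_1=2$ and $d_2=1$, and let $S$ and $\mu$ be the restrictions of $R$ to the two blocks. By Prop.~\ref{prop:divides}, $X_2$ is invertible, so its monodromy with the simple object $X_1$ is a scalar $\nu^2$. Changing crossings between the two colors separates any colored link into two monochromatic ones. Its invariant is therefore the product of the invariants given by $S$ and $\mu$, times $\nu^{2\ell}$, where $\ell$ is the linking number. So $R$ has the character of $S\boxplus_\nu\mu$, and this character depends only on the class of $S$. If $S$ is diagonal, so is $S\boxplus_\nu\mu$.
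\end{proof}

\end{document}
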